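\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[H\"older conjugacy and uniform hyperbolicity]{H\"older conjugacy and
uniform hyperbolicity: Katok's question for smooth surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A. Katok asked whether a diffeomorphism that is H\"older conjugate to an Anosov
diffeomorphism is itself Anosov. Counterexamples were known only below class
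$C^3$. We construct counterexamples on the two-torus that are $C^\infty$ and area
preserving, and others that are real analytic. We also find when the answer is
positive on surfaces: a $C^r$ diffeomorphism is Anosov as soon as the product of
the H\"older exponents of the conjugacy and of its inverse exceeds
$1/\min\{r,3\}$, and this number is optimal for every $r>1$.
\end{abstract}

\maketitle

\section{Introduction}

Much of the behaviour of an Anosov diffeomorphism survives a H\"older change of
coordinates: expansiveness, shadowing, and the exponential speed at which orbits
approach and leave each other. The definition, however, concerns the derivative,
which such a change of coordinates ignores. Motivated by the rigidity of higher
rank actions, A. Katok asked whether a diffeomorphism that is H\"older conjugate
to an Anosov diffeomorphism must be Anosov (see \cite{COP,Go}).

\begin{definition}[H\"older conjugacy]
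We say that $g$ is \emph{$(\alpha,\beta)$-conjugate} to $f$ if $h\circ g=f\circ h$
for a homeomorphism $h$ such that $h$ is $\alpha$-H\"older and $h^{-1}$ is
$\beta$-H\"older. We say that $g$ is \emph{H\"older conjugate} to $f$ if this
holds for some $\alpha,\beta\in(0,1]$.
\end{definition}

Let us recall what is known. Castro, Oliveira and Pinheiro \cite{COP} observed
that a H\"older conjugacy keeps the Lyapunov exponents of the periodic points away
from zero. They deduced uniform hyperbolicity from a non uniform hyperbolicity
condition on the periodic points, assuming that the splitting over these points
extends continuously to their closure. DeWitt and Gogolev \cite{DG} obtained such a
splitting when the periodic exponents are nearly constant. Fisher \cite{Fi} proved
that the answer to Katok's question is positive for $C^{1+\mathrm{Lip}}$
diffeomorphisms when $\alpha\beta>1/2$; a short proof is in \cite{Go}. Tikhomirov
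\cite{Ti} extended this to H\"older shadowing with exponent above $1/2$, and gave a
non hyperbolic circle diffeomorphism with shadowing exponent $1/3$.

In the opposite direction, Gogolev \cite{Go} constructed counterexamples on $\T^2$
of class $C^r$ for every $r<3$. In class $C^{1+\mathrm{Lip}}$ his exponents are
close to $1/2$ and $1/4$. One of his exponents tends to zero as $r\to3$, and he
points out that his arguments fail in class $C^3$ and higher. To our knowledge the
question has remained open in these classes, and the optimal condition on
$\alpha\beta$ has not been known in any class.

Our first result is that neither smoothness nor the preservation of area makes the
answer positive.

\begin{maintheorem}\label{thA}
Let $L\in SL(2,\Z)$ have trace at least $4$. Arbitrarily $C^0$ close to $L$ there
are $C^\infty$ area preserving diffeomorphisms of $\T^2$ that are H\"older
conjugate to $L$ and are not Anosov.
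\end{maintheorem}

Without an invariant area we obtain analytic examples, and we control the
exponents.

\begin{maintheorem}\label{thB}
For every $\gamma<1/3$ there is a real analytic diffeomorphism of $\T^2$ that is
not Anosov and is $(\alpha,\beta)$-conjugate to a $C^\infty$ Anosov
diffeomorphism, with $\alpha\beta>\gamma$. For $1<r<3$ and $\gamma<1/r$ there is
such an example of class $C^r$.
\end{maintheorem}

These exponents cannot be improved, because above them the answer is positive.

\begin{maintheorem}\label{thC}
Let $1<r\le3$, and let $g$ be a $C^r$ diffeomorphism of a closed connected surface
that is $(\alpha,\beta)$-conjugate to a $C^1$ Anosov diffeomorphism. If
$\alpha\beta>1/r$, then $g$ is Anosov.
\end{maintheorem}

Thus on surfaces the critical value of $\alpha\beta$ in class $C^r$ is exactly
$1/\min\{r,3\}$, for every $r>1$, including $r=\infty$ and the analytic class. In
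particular Fisher's number $1/2$ is optimal in class $C^2$, and drops to $1/3$ in
class $C^3$.

\begin{remark}
Products with hyperbolic automorphisms give examples as in Theorems \ref{thA} and
\ref{thB} on $\T^d$ for every $d\ge4$. The examples on $\T^2$ have uniformly
hyperbolic periodic points, by the observation of \cite{COP} recalled above. So the
continuity assumption in \cite{COP} cannot be dropped, even for smooth area
preserving maps conjugate to a linear one. For horseshoes its necessity was shown
in \cite{CLR}.
\end{remark}

All our examples have an orbit of heteroclinic tangency. Such maps, on the
boundary of the Anosov diffeomorphisms, were studied by Enrich \cite{En}, by
Bonatti, D\'\i az and Vuillemin \cite{BDV} and, in the conservative case, by
Carvalho \cite{Ca}. These works provide a topological conjugacy. Katok suggested
them as candidates for a counterexample, and our local model is the one used in
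\cite{Go}.

The obstacle in class $C^3$ is the following. The angle between the invariant
directions does not change sign, so it vanishes to second order at the tangency. An
orbit passing at distance $\rho$ may therefore lose a factor $\rho^2$ of expansion.
If area is preserved, this can be all the expansion that it collects while
approaching and leaving the tangency. We show that such a total loss forces a
relation between the past and the future of the orbit, and that for most values of
a parameter these relations cannot pile up. The exclusion of parameters is in the
spirit of Jakobson \cite{Ja} and Benedicks and Carleson \cite{BC}, but it has to
control all orbits at once. This occupies Sections \ref{s2} and \ref{s3}. In Section
\ref{s4} the loss is compensated by dissipation. Section \ref{s5} contains the proof
of Theorem \ref{thC}.

The letters $C$ and $c$ denote positive constants that may change from line to
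line, and $A\asymp B$ means $cB\le A\le CB$. For non integer $r$, $C^r$ is the usual
H\"older class.

\section{The conservative case: returns to a cubic tangency}\label{s2}

Let $L$ be as in Theorem \ref{thA}. We use linear coordinates $z=(u,s)$ in which
$L(u,s)=(\la u,\la^{-1}s)$, $\la>1$, and the norm $|z|=\max\{|u|,|s|\}$. The
condition on the trace gives two fixed points $P\neq Q$. Fix
$R\in W^s(P)\cap W^u(Q)$.

We begin with the local model. The case $p<3$ is needed only in Section \ref{s4}.

\begin{lemma}\label{model}
Let $1<p\le3$. There is an odd, area preserving diffeomorphism $\Theta=(U,S)$ of
$\R^2$, equal to the identity outside the unit disc, such that $D\Theta(0)$ is the
rotation by $\pi/2$ and
\[
\partial_uU(z)\ge c\min\{1,|z|\}^{p-1}.
\]
It is of class $C^r$ for all $r<p$, and of class $C^\infty$ if $p=3$.
\end{lemma}

\begin{proof}
Choose a non increasing function $\gamma$, smooth on $(0,\infty)$, with
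$\gamma(t)=\pi/2-ct^{p-1}$ near $0$, $\gamma(t)=0$ for $t\ge1$, and
$t|\gamma'(t)|\le1$. Let $\Theta$ rotate the Euclidean circle of radius $t$ by the
angle $\gamma(t)$. Then $U=u\cos\gamma-s\sin\gamma$ and
\[
\partial_uU=\cos\gamma+|\gamma'|\,t^{-1}(u^2\sin\gamma+us\cos\gamma)
\ge\tfrac12\cos\gamma.\qedhere
\]
\end{proof}

Take $p=3$. For $\kappa\in[1,2]$ put
$\Theta_\kappa(u,s)=(\kappa U(u/\kappa,s),S(u/\kappa,s))$, and call $U_\kappa$ its
first component. The map $\Theta_\kappa$ preserves area and is supported in
$\{|z|\le2\}$. On bounded sets, uniformly in $\kappa$,
\begin{equation}\label{loc}
\begin{gathered}
U_\kappa(z)=-\kappa s+O(|z|^3),\qquad \partial_uU_\kappa(z)\asymp|z|^2,\\
|\Theta_\kappa z|\asymp|z|,\qquad |\partial_\kappa\Theta_\kappa(z)|\le C|z|.
\end{gathered}
\end{equation}
Let $\eta>0$ be small. We define a $C^\infty$ area preserving diffeomorphism
$g=g_\kappa$ of $\T^2$ by
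\[
g(R+\eta z)=L(R+\eta\,\Theta_\kappa z)\quad\text{for }|z|\le2,
\qquad g=L\quad\text{elsewhere}.
\]
In this section and the next, constants do not depend on $\eta$ or $\kappa$. The map
$g$ is not Anosov. Indeed, the $L$-orbit of $R$ does not come back near $R$, and
$Dg(R)$ sends the $u$-direction to the $s$-direction. So the vector $\partial_u$ at
$R$ is contracted both in the future and in the past.

Write a lift of $g$ as $G=L+(\psi^u,\psi^s)$, with $\psi^u,\psi^s$ periodic and
$O(\eta)$. The usual formula
\[
h=\mathrm{id}+\Big(\sum_{n\ge0}\la^{-n-1}\psi^u\circ G^n,\
-\sum_{n\ge1}\la^{1-n}\psi^s\circ G^{-n}\Big)
\]
defines a map of $\T^2$ with $h\circ g=L\circ h$ and $d(h,\mathrm{id})\le C_1\eta$.
It is onto, and it is H\"older because $G^{\pm1}$ are Lipschitz. We have to show
that, for suitable $\kappa$, it has a H\"older inverse. Put $D=2C_1+3$.

\begin{definition}[Chains]
A \emph{$\kappa$-chain} consists of points $z_m,\dots,z_n$ with $|z_i|\le D$ and of
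integers $T_m,\dots,T_{n-1}\ge1$ such that
\[
L^{T_i}(R+\eta z_i')=R+\eta z_{i+1}\ \text{ in }\T^2,
\qquad z_i'=(u_i',s_i'):=\Theta_\kappa z_i .
\]
The \emph{depth} $\ell_i$ is the largest integer $\ell\ge0$ with
$|z_i|\le D\la^{-\ell}$, and $\rho_i=\la^{-\ell_i}$. The \emph{gain} of the $i$-th
gap is $w_i=T_i-\ell_i-\ell_{i+1}$. We also fix integers $\tau_i$ with
$\tau_{i+1}-\tau_i=w_i$.
\end{definition}

Thus $|z_i|\asymp|z_i'|\asymp\rho_i$. The next lemma shows in particular that all
depths are finite when $n>m$.

\begin{lemma}\label{return}
In every chain, $\la^{-T_i}\le C\eta^2|u_i'|\,|s_{i+1}|$. Hence
\begin{equation}\label{gain}
\la^{-w_i}\le C\eta^2\min\{|u_i'|/\rho_i,\ |s_{i+1}|/\rho_{i+1}\}\le C\eta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $P\ne Q$, there is $c_0>0$ such that $d(L^jR,L^{-j'}R)\ge3c_0$ for all
$j,j'\ge0$ that are not both zero. Assume $2D\eta\le c_0$ and write $T=T_i$. For
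$0\le j\le T$ we have $L^jR+\eta L^jz_i'=L^{j-T}R+\eta L^{j-T}z_{i+1}$, so
\[
\eta\la^j|u_i'|+\eta\la^{T-j}|s_{i+1}|\ge2c_0 .
\]
The first term is less than $c_0$ for $j=0$ and greater than $c_0$ for $j=T$. Let
$j$ be the first index at which it is at least $c_0$. Then the second term is at
least $c_0$ at $j-1$. Multiplying, we get
$\eta^2\la^{T+1}|u_i'||s_{i+1}|\ge c_0^2$.
\end{proof}

We denote by $w_*$ the least gain that occurs in any chain, for any $\kappa$. By
\eqref{gain}, $w_*\to\infty$ as $\eta\to0$.

\begin{definition}[Parallel chains]
A $\kappa$-chain $(z_i)$ and a $\tilde\kappa$-chain $(\tilde z_i)$, with the same
indices and the same times $T_i$, are \emph{parallel} if
$\Delta z_{i+1}=L^{T_i}\Delta z_i'$ for all $i$. Here $\Delta z_i=z_i-\tilde z_i$,
and similarly for the other quantities. We put
$\bar\ell_i=\min\{\ell_i,\tilde\ell_i\}$, define $\bar\rho_i,\bar w_i,\bar\tau_i$
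from these depths as before, and set $\delta=|\kappa-\tilde\kappa|$ and
\[
a_i=|\Delta u_i'|/\bar\rho_i,\qquad b_i=|\Delta s_i|/\bar\rho_i,\qquad
e_i=\bar\rho_i\max\{|\Delta z_i|,|\Delta z_i'|\}.
\]
\end{definition}

Note that $\bar w_i\ge w_i$, that $a_i,b_i\le C$, and that $e_i\le C\bar\rho_i^2$.

\begin{lemma}\label{compare}
If $\eta$ is small, parallel chains with indices $m,\dots,n$ satisfy
\begin{gather}
a_i\le C(\bar\rho_i|\Delta u_i|+b_i+\delta),\label{node}\\
\la^{\bar w_i}a_i=\bar\rho_{i+1}|\Delta u_{i+1}|\le e_{i+1},\qquad
\la^{\bar w_i}b_{i+1}\le e_i,\label{gap}\\
e_i\le C\big(\delta+\la^{-(\bar\tau_i-\bar\tau_m)/2}b_m
+\la^{-(\bar\tau_n-\bar\tau_i)/2}a_n\big).\label{maxp}
\end{gather}
\end{lemma}

\begin{proof}
The mean of $\partial_uU_\kappa$ on the segment from $\tilde z_i$ to $z_i$ is a
number $\theta_i\asymp\bar\rho_i^2$, by \eqref{loc}, and
\[
\Delta u_i'=\theta_i\Delta u_i+O(|\Delta s_i|)+O(\delta\bar\rho_i).
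\]
This gives \eqref{node}, and also $\bar\rho_i|\Delta u_i|\le C(a_i+b_i+\delta)$.
Since $|\Delta z_i'|\le C(|\Delta z_i|+\delta\bar\rho_i)$, we get
$e_i\le C(a_i+b_i+\delta)$. The relations \eqref{gap} follow from
$\la^{\bar w_i}=\la^{T_i}\bar\rho_i\bar\rho_{i+1}$.

Let $E_i$ be the bracket in \eqref{maxp}, increased by an arbitrarily small positive
number, and let $\Gamma=\max e_i/E_i$. We have $a_n\le E_n$. For $i<n$,
\eqref{gap} gives
$a_i\le\la^{-\bar w_i}\Gamma E_{i+1}\le\la^{-w_*/2}\Gamma E_i$. The same holds for
$b_i$, with $m$ in place of $n$. So $\Gamma\le C(3+2\la^{-w_*/2}\Gamma)$, and
$\Gamma\le6C$ when $w_*$ is large.
\end{proof}

The lemma gives exponential estimates in terms of the gain. To obtain them in terms
of time, we need the depths to be dominated by the gains.

\begin{proposition}\label{holder}
Let $\eta$ be small. Suppose there is $M$ such that every $\kappa$-chain with $n>m$
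satisfies
\begin{equation}\label{pack}
\sum\ell_i\le M\Big(\sum w_i+\max\ell_i\Big).
\end{equation}
Then $h$ is a homeomorphism and $h^{-1}$ is H\"older.
\end{proposition}

\begin{proof}
From \eqref{pack} and $\max\ell_i\le\max T_i$ we get
$\sum T_i\le(2M+1)\sum w_i+2M\max T_i$. For two parallel $\kappa$-chains we have
$w_i\le\bar w_i$ and $T_i\le\bar w_i+2\max\bar\ell_j$. Hence
\begin{equation}\label{time}
\sum T_i\le(4M+1)\Big(\sum\bar w_i+\max\bar\ell_i\Big).
\end{equation}
Put $\vartheta=1/(24M+6)$. If $d(hx,hy)\le\eta\la^{-N}$, then
\begin{equation}\label{close}
d(g^tx,g^ty)\le(2C_1+1)\eta\qquad\text{for }|t|\le N .
\end{equation}
So it suffices to show that \eqref{close} implies
$d(x,y)\le C\la^{-\vartheta N/4}$. Let $x\ne y$. Call $t$ a \emph{visit} if $g^tx$ or
$g^ty$ lies in $R+\eta\{|z|\le2\}$. At other times the difference of the two orbits
evolves by $L$. Therefore the visits $t_m<\dots<t_n$ in $[-N,N]$ define two parallel
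$\kappa$-chains, with $T_i=t_{i+1}-t_i$ and $\delta=0$.

Assume first that $t_0=0$ is a visit. We claim that $e_0\le C\la^{-\vartheta N}$.
This is clear if $\bar\ell_0\ge\vartheta N$. Otherwise we find $n'\in[0,n]$ with
\[
\la^{-(\bar\tau_{n'}-\bar\tau_0)/2}a_{n'}\le C\la^{-\vartheta N},
\]
as follows. If $\bar\ell_i\ge\vartheta N$ for some $0<i\le n$, take $n'=i-1$ and use
$a_{i-1}\le e_i\le C\bar\rho_i^2$. If $\bar\tau_n-\bar\tau_0\ge2\vartheta N$, take
$n'=n$. In the remaining case \eqref{time} gives $t_n\le N/2$. As there is no visit
in $(t_n,N]$, we have $|\Delta u_n'|\le C\la^{-N/2}$ and
$a_n\le C\la^{-N/2+\vartheta N}$, so again $n'=n$ works. In the same way we find
$m'\in[m,0]$ with
$\la^{-(\bar\tau_0-\bar\tau_{m'})/2}b_{m'}\le C\la^{-\vartheta N}$. Now \eqref{maxp},
applied to the indices $m',\dots,n'$, proves the claim. Since
$|\Delta z_0|^2\le Ce_0$, we get $d(x,y)\le C\la^{-\vartheta N/2}$.

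In general, this shows that the two orbits are at distance at most
$C\la^{-\vartheta N/4}$ at every visit in $[-N/2,N/2]$. The $u$-component of $x-y$ is
at most their distance at the first visit in $[0,N/2]$, or at most $C\la^{-N/2}$ if
there is none. The $s$-component is bounded in the same way, using the past.
\end{proof}

\section{The conservative case: exclusion of parameters}\label{s3}

We keep the notation of Section \ref{s2}, and prove that \eqref{pack} holds for most
$\kappa$. Everything rests on the relation $u_i'=-\kappa s_i+O(\rho_i^3)$. Because of
it, after a return of depth $\ell_i$ the past of a chain essentially determines its
future, until a gain $\ell_i$ has accumulated. If a deep return is surrounded by such
determined stretches, there are few possibilities for its past and its future, and
the same relation then determines $\kappa$. We fix $\eps=1/100$.

\begin{definition}[Crowded index]
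Let $i$ be an index of a chain, with depth $H=\ell_i\ge1$. Put
$W_i=[\tau_i-H,\tau_i+H]$. Let $W_i'$ be the largest subinterval of $W_i$ that
contains $\tau_i$ and has in its interior no point $\tau_j$ with $j\ne i$ and
$\ell_j\ge H/2$. The \emph{free set} of $i$ is
\[
F_i=W_i'\setminus\bigcup_j\big[\tau_j,\ \tau_j+\min\{\ell_j,\eps H\}\big].
\]
The index $i$ is \emph{crowded} if the length $|F_i|$ is less than $\eps H$.
\end{definition}

The following lemma is a version of the classical passage from porosity to a
Carleson packing condition. Put $I_i=[\tau_i,\tau_i+\ell_i]$.

\begin{lemma}\label{packing}
There is an absolute constant $M$ with the following property. Let $H\le\infty$, and
suppose that a chain has no crowded index of depth less than $H$. Then for every
interval $J$,
\[
\sum\{\ell_i:\ \ell_i<H,\ I_i\subset J\}\le M|J| .
\]
\end{lemma}

\begin{proof}
We consider only indices with $1\le\ell_i<H$. If three of them, $j<i<k$, have depths
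in $[t,2t]$, then $W_i'\subset[\tau_j,\tau_k]$ and so $\tau_k-\tau_j\ge\eps t$.
Summing over dyadic ranges of depths, we find an absolute constant $M_0$ such that,
for all $\tau\in\R$ and $t>0$,
\begin{equation}\label{onescale}
\sum\{\ell_i:\ \ell_i\le t,\ |\tau_i-\tau|\le2\ell_i/\eps\}\le M_0t .
\end{equation}

Let $\Gamma$ be the best constant in the lemma for the given chain. It is finite,
since the chain is. Fix $J$ and consider the indices with $I_i\subset J$. If
$W_i\not\subset J$, then $W_i$ contains the left endpoint of $J$. By
\eqref{onescale}, these indices contribute at most $M_0|J|$. Among the others, select
greedily, in order of decreasing depth, indices $k$ with pairwise disjoint windows
$W_k\subset J$. Each remaining index $i$ can then be assigned to a selected $k$ with
$\ell_i\le\ell_k$ and $W_i\cap W_k\ne\emptyset$. We assign $k$ to itself.

Fix a selected $k$. By \eqref{onescale}, the indices assigned to $k$ such that
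$\ell_i\ge\eps\ell_k$, or such that $W_i$ contains an endpoint of $W_k$, contribute
at most $3M_0\ell_k$. For all the other indices assigned to $k$ we have
$I_i\subset W_k\setminus F_k$. The union of these $I_i$ has length at most
$(2-\eps)\ell_k$. Applying the definition of $\Gamma$ to each of its components, we
see that they contribute at most $\Gamma(2-\eps)\ell_k$. Since
$2\sum\ell_k\le|J|$, we obtain $\Gamma\le3M_0+\Gamma(1-\eps/2)$. So
$\Gamma\le6M_0/\eps$.
\end{proof}

\begin{proposition}\label{exclusion}
If $\eta$ is small, the set of $\kappa\in[1,2]$ for which some $\kappa$-chain has a
crowded index has outer Lebesgue measure at most $C\la^{-w_*/8}$.
\end{proposition}

\begin{proof}
Let $\mathcal B_H$ be the set of $\kappa$ for which the least depth of a crowded
index, among all $\kappa$-chains, is $H$. If $\ell_i=H\le w_*$, then
$(\tau_i-H,\tau_i)$ contains no $\tau_j$, so $|F_i|\ge(1-\eps)H$. Thus $\mathcal B_H$
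is empty for $H\le w_*$. We fix $H>w_*$ and prove that $\mathcal B_H$ has outer
measure at most $\la^{-H/8}$. To do so we attach to each $\kappa\in\mathcal B_H$ a
code, in such a way that there are at most $\la^{17\eps H}$ codes, and that two
parameters with the same code differ by at most $\la^{-H/3}$. Throughout, $w_*$, and
hence $H$, is as large as we wish.

\smallskip\noindent\emph{Step 1: the code.}
Choose a $\kappa$-chain in which the index $0$ is crowded, with $\ell_0=H$ and
$\tau_0=0$. Let $m\le0\le n$ now denote the first and the last index with $\tau_i$ in
the interior of $W_0'$. The points $\tau_m,\dots,\tau_n$ cut $W_0'$ into intervals.
Each of them lies in $F_0$ except for an initial part of length at most $\eps H$, so
it has length at most $2\eps H$. Therefore one of two cases holds on the right:
\begin{itemize}
\item the right end is \emph{open}: $W_0'$ ends at $H$, and $\tau_n\ge(1-2\eps)H$;
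\item the right end is \emph{closed}: $W_0'$ ends at $\tau_{n+1}<H$, with
$\ell_{n+1}\ge H/2$ and $w_n\le2\eps H$.
\end{itemize}
The same holds on the left. In all cases the indices $\pm1$ belong to the chain, and
$w_{-1}\le2\eps H$.

Put $\hat\ell_j=\min\{\ell_j,\eps H\}$ and
$\mathcal J=\{j\le n:\tau_j\ge\tau_m+4\eps H\}$. For $m\le i<n$, let $\varphi_i$ be
the length of the part of $[\tau_i,\tau_{i+1}]$ not covered by the intervals
$[\tau_j,\tau_j+\hat\ell_j]$, $j\in\mathcal J$. Then
\[
\sum\varphi_i\le|F_0|+5\eps H\le6\eps H .
\]
Define
\[
X_i=\la^{w_i}u_i'/\rho_i,\qquad Y_i=\la^{w_{i-1}}s_i/\rho_i,\qquad
N_i=\lceil(C_3+2)\la^{\varphi_i}\rceil,
\]
where $C_3$ is a constant given in Step 2. The code consists of:
\begin{enumerate}
\item the integer $\lfloor\la^{2\eps H}\kappa\rfloor$;
\item the list $(\ell_m,w_m,\ell_{m+1},\dots,w_{n-1},\ell_n)$;
\item the residue of $\lfloor X_i\rfloor$ modulo $N_i$, for $m\le i<n$;
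\item the type of each end, together with $w_n$ and $\lfloor X_n\rfloor$ if the right
end is closed, and with $w_{m-1}$ and $\lfloor Y_m\rfloor$ if the left end is closed.
\end{enumerate}
Note that the list determines $m$, $n$ and the numbers $N_i$, because $\ell_0$ is its
only depth equal to $H$.

Item (1) takes at most $\la^{3\eps H}$ values. We have $n-m\le2H/w_*$ and
$\sum w_i\le2H$. By the minimality of $H$, Lemma \ref{packing} applies and gives
$\sum_{i\ne0}\ell_i\le3MH$. So the list has at most $5H/w_*$ entries, which are non
negative integers with sum at most $(3M+3)H$. There are at most
$(CMw_*)^{5H/w_*}\le\la^{\eps H}$ such lists. Given the list, item (3) takes at most
$(C_3+3)^{n-m}\la^{6\eps H}\le\la^{7\eps H}$ values. At a closed end, $|X_n|$ or
$|Y_m|$ is at most $C\la^{2\eps H}$, so item (4) takes at most $\la^{6\eps H}$ values.
Altogether there are at most $\la^{17\eps H}$ codes.

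From now on $\kappa$ and $\tilde\kappa$ have the same code. Then
$\delta\le\la^{-2\eps H}$. On the indices $m,\dots,n$ the two chosen chains have the
same depths, gains and times, so we omit the bars.

\smallskip\noindent\emph{Step 2: the chains are parallel on $m,\dots,n$.}
Assume that they are parallel on $m,\dots,i$, with $i<n$. Let $m<j\le i$. By
\eqref{gap}, and by \eqref{maxp} on $m,\dots,j-1$,
\[
b_j\le\la^{-w_{j-1}}e_{j-1}\le
C\big(\delta+\la^{-(\tau_j-\tau_m)/2}+a_{j-1}\big).
\]
Moreover $a_{j-1}\le\la^{w_{j-1}}a_{j-1}=\rho_j|\Delta u_j|\le C\la^{-2\ell_j}$. So
\eqref{node} gives a constant $C_2$ such that
\[
a_j\le C_2\big(\min\{\la^{w_{j-1}}a_{j-1},\ \la^{-2\ell_j}\}+\la^{-2\eps H}\big)
\qquad(j\in\mathcal J,\ j\le i).
\]
If $\la^{w_*}\ge C_2+1$, induction on $k$ shows that
\begin{equation}\label{forced}
a_k\le2C_2\la^{2(\tau_k-\tau_j-\hat\ell_j)}
\qquad(j\in\mathcal J,\ j\le k\le i).
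\end{equation}
The covered part of $[\tau_i,\tau_{i+1}]$ is an initial segment of length
$w_i-\varphi_i$. If this length is positive, there is $j\in\mathcal J$ with $j\le i$
and $\tau_j+\hat\ell_j-\tau_i\ge w_i-\varphi_i$. Then \eqref{forced} gives
$a_i\le2C_2\la^{-(w_i-\varphi_i)}$. If it is zero, we use $a_i\le C$. In both cases
\[
|X_i-\tilde X_i|=\la^{w_i}a_i\le C_3\la^{\varphi_i},
\]
with $C_3$ independent of the code. The integer parts of $X_i$ and $\tilde X_i$ are
congruent modulo $N_i$ and differ by less than $N_i$. Hence they are equal, and
$\la^{T_i}\rho_{i+1}|\Delta u_i'|=|X_i-\tilde X_i|<1$.

The vector $v=\eta(L^{T_i}\Delta z_i'-\Delta z_{i+1})$ belongs to the lattice $\Z^2$.
Its components satisfy $|v_u|\le C\eta/\rho_{i+1}$ and $|v_s|\le C\eta\rho_{i+1}$, so
$|v_uv_s|\le C\eta^2$. On the other hand $|v_uv_s|\ge c$ for all nonzero lattice
vectors. Indeed, this product is nonzero and $L$-invariant, and a power of $L$ makes
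its two factors comparable. So $v=0$, and the chains are parallel on $m,\dots,i+1$.

\smallskip\noindent\emph{Step 3: the ends.}
We claim that
\begin{equation}\label{ends}
\mathcal E:=\la^{\tau_m/2}b_m+\la^{-\tau_n/2}a_n\le C\la^{-(1/2-\eps)H}.
\end{equation}
At an open end this follows from $a_n,b_m\le C$. Suppose that the right end is
closed. The depths $\ell_{n+1}$ and $\tilde\ell_{n+1}$ may differ, but the number
$T=w_n+\ell_n=T_n-\ell_{n+1}$ is the same for both chains. Write $R=Q+(u_R,0)$ and
$\ell=\ell_{n+1}\ge H/2$. Then, in $\T^2$,
\[
L^T(R+\eta z_n')=L^{-\ell}(R+\eta z_{n+1})
=Q+\big(\la^{-\ell}(u_R+\eta u_{n+1}),\ \eta\la^{\ell}s_{n+1}\big),
\]
and the last vector is $(O(\la^{-H/2}),O(\eta))$. The same holds for the other chain.
Thus $\eta L^T\Delta z_n'$ is congruent to a vector $(O(\la^{-H/2}),O(\eta))$ modulo
the lattice. Its $u$-component is $\eta(X_n-\tilde X_n)$, which is less than $\eta$ in
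absolute value by item (4), and its $s$-component is $O(\eta)$. Both vectors are
small, so they are equal. Using \eqref{gain},
\[
a_n=\la^{-w_n}|X_n-\tilde X_n|\le C\eta^2\cdot\eta^{-1}\la^{-H/2}\le C\la^{-H/2}.
\]
At a closed left end, the same argument with $L^{-1}$, $P$ and $Y_m$ gives
$b_m\le C\la^{-H/2}$. This proves \eqref{ends}.

\smallskip\noindent\emph{Step 4: the code determines the parameter.}
Put $\sigma=|s_0|/\rho_0$. By \eqref{gain} and \eqref{loc},
\[
\la^{-w_{-1}}\le C\eta^2\sigma,\qquad \la^{-w_0}\le C\eta^2(\sigma+\rho_0^2).
\]
In particular $\sigma\ge\la^{-2\eps H}$. By \eqref{gap} and \eqref{maxp},
\[
a_0\le C(\la^{-w_0}\delta+\mathcal E),\qquad
b_0\le C(\la^{-w_{-1}}\delta+\mathcal E).
\]
(If $n=0$ or $m=0$, the corresponding inequality holds by the definition of
$\mathcal E$.) Subtracting the relations $u_0'=-\kappa s_0+O(\rho_0^3)$ for the two
chains, we get
\[
\delta\sigma\le a_0+2b_0+C\rho_0^2\le C\eta^2\delta\sigma+C(\mathcal E+\rho_0^2).
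\]
For small $\eta$ the first term on the right is absorbed on the left. So
$\delta\le C\la^{-(1/2-3\eps)H}\le\la^{-H/3}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
For small $\eta$, Proposition \ref{exclusion} gives parameters $\kappa$ for which no
$\kappa$-chain has a crowded index. In fact they fill all of $[1,2]$ except for a set
whose measure tends to zero with $\eta$. For such $\kappa$, Lemma \ref{packing} with
$H=\infty$ and $J=[\tau_m,\tau_n+\max\ell_i]$ gives \eqref{pack}. By Proposition
\ref{holder}, $g_\kappa$ is H\"older conjugate to $L$. It is not Anosov, and it is
$O(\eta)$-close to $L$.
\end{proof}

\section{The dissipative case: analytic examples}\label{s4}

We now create the tangency in a nonlinear Anosov diffeomorphism, chosen so that the
loss at a return is a small power of the expansion collected before it. Fix an
integer $k\ge10$. In this section constants may depend on $k$.

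We recall some standard facts \cite{KH}. Let $f$ be an Anosov diffeomorphism of
$\T^2$. For nearby points $x,y$, let $d^u(x,y)$ and $d^s(x,y)$ be the lengths of the
unstable arc from $x$, and of the stable arc from $y$, to the point
$W^u_{\rm loc}(x)\cap W^s_{\rm loc}(y)$. Then $d\asymp d^u+d^s$. Put
$J^u_T(x)=\|Df^T|E^u(x)\|$ and $J^s_T(x)=\|Df^T|E^s(x)\|^{-1}$. If $f$ is $C^2$, its
invariant foliations are $C^1$. If moreover the orbits of $x$ and $y$ stay close up to
time $T$, then $J_T^{u}(x)\asymp J_T^{u}(y)$, $J_T^{s}(x)\asymp J_T^{s}(y)$ and
\[
d^u(f^Tx,f^Ty)\asymp J^u_T(x)\,d^u(x,y),\qquad
d^s(f^Tx,f^Ty)\asymp d^s(x,y)/J^s_T(x).
\]
These constants, and the bounds for the derivatives of local holonomies, are uniform
on a $C^2$ neighbourhood of $f$.

Let $L,P,Q$ be as in Section \ref{s2}. Choose a smooth non decreasing function
$\phi$, equal to $\la^{-k}$ near $0$ and to $1$ beyond a small radius, with
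$t\phi'(t)\le\delta_0\phi(t)$ for a small $\delta_0$. With $\|z\|$ the Euclidean
norm, define a diffeomorphism $\Phi$ by $\Phi(u,s)=(u,\phi(\|z\|)s)$ around $P$, by
$\Phi^{-1}(u,s)=(\phi(\|z\|)u,s)$ around $Q$, and by $\Phi=\mathrm{id}$ elsewhere. Put
$f_0=L\circ\Phi$. The off-diagonal entries of $Df_0$ are $O(\delta_0)$. Its first
diagonal entry is at least $\la-O(\delta_0)$, and its second lies in
$(0,\la^{-1}+O(\delta_0)]$. So $f_0$ is Anosov, by the cone criterion for
$|v_s|\le|v_u|$ and $|v_u|\le|v_s|$. It is linear near $P$, with eigenvalues
$\la,\la^{-k-1}$, and near $Q$, with eigenvalues $\la^{k+1},\la^{-1}$.

Let $R$ now be a point of $W^s(P)\cap W^u(Q)$ for $f_0$. For $f$ close to $f_0$, let
$V^s_f$ and $V^u_f$ be the continuations of small arcs of $W^s(P)$ and $W^u(Q)$
centred at $R$.

\begin{lemma}\label{background}
There are a $C^5$ neighbourhood $\mathcal U$ of $f_0$ and a neighbourhood $B$ of $R$
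such that the following holds for $f\in\mathcal U$, with uniform constants.
\begin{enumerate}
\item There are $C^2$ line fields $\hat E^s_f,\hat E^u_f$ on $B$, depending
continuously on $f$ in the $C^2$ topology and of class $C^\infty$ for $f=f_0$, such
that
\[
\angle(E^s_f,\hat E^s_f)(x)\le Cd(x,V^s_f)^3,\qquad
\angle(E^u_f,\hat E^u_f)(x)\le Cd(x,V^u_f)^3 .
\]
\item If $x\in B$, $f^Tx\in B$ and $T\ge1$, then
\[
J^s_T(x)\ge c\,d(x,V^s_f)^{-k},\qquad J^u_T(x)\ge c\,d(f^Tx,V^u_f)^{-k}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we treat only the stable direction. Below, $o(1)$ is small with
$\mathcal U$. Let $O$ be a small box around $P$, away from $R$, near which $f_0$ is
linear. With a fixed cut-off function, extend $f|O$ to a diffeomorphism $\bar f$ of
$\R^2$ that is $C^5$ close to $\mathrm{diag}(\la,\la^{-k-1})$. Describe line fields by
their slopes $v_u/v_s$, and let $\bar f$ act on them by pull-back. For the linear map
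this operator has norm at most $\la^{3}\la^{-k-2}<1$ on $C^3$. So for $\bar f$ it
preserves the unit ball of $C^3$, and it is a contraction for the $C^0$ distance. By
the Arzel\`a--Ascoli theorem its fixed point is $C^2$, and depends continuously on $f$
in $C^2$. For $f_0$ it is constant. Fix $n_0$ such that $f_0^{n_0}(V^s_{f_0})$ is well
inside $O$, and let $\hat E^s_f$ be the pull-back of this field by $f^{n_0}$. Take $B$
so small that it is disjoint from $O$ and from $f^j(B)$ for $1\le j\le n_0$.

Let $x\in B$ and $\rho=d(x,V^s_f)$. From time $n_0$ on, the orbit of $x$ stays in $O$
for a number $n\le\infty$ of steps, and $(\la+o(1))^{-n}\le C\rho$. Along these steps
both line fields are invariant, and pulling back contracts the difference of their
slopes by $\la^{-k-2}+o(1)$ at each step. This gives (1). In (2) we have $T\ge n_0+n$,
so $J^s_T(x)\ge c(\la^{k+1}-o(1))^n\ge c\rho^{-k}$.
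\end{proof}

Take $C^\infty$ coordinates $z=(u,s)$ centred at $R$ in which $\hat E^u_{f_0}$ and
$\hat E^s_{f_0}$ are the coordinate directions. Then $V^u_{f_0}$ and $V^s_{f_0}$ lie in
the axes. Let $e^u_f,e^s_f,\hat e^u_f,\hat e^s_f$ be the unit vector fields that span
the four line fields, oriented like $\partial_u$ and $\partial_s$. Put
$B_\eta=\{|z|\le3\eta\}$.

\begin{proposition}\label{criterion}
Given $1<p\le3$ and $C_0$, the following holds for small $\eta$. Let $f\in\mathcal U$,
and let $\Theta$ be a $C^1$ diffeomorphism supported in $B_\eta$ with
$\|D\Theta^{\pm1}\|\le C_0$. Suppose there is $z_*\in V^u_f\cap B_\eta$ with
$\Theta z_*\in V^s_f$ such that the function
\[
\theta(z)=\det\big(D\Theta(z)e^u_f(z),\ e^s_f(\Theta z)\big)
\]
vanishes at $z_*$ and satisfies $\theta(z)\ge|z-z_*|^{p-1}$ on $B_\eta$. Then
$g=f\circ\Theta$ is not Anosov, and it is $(\alpha,\beta)$-conjugate to $f$ with
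\[
\alpha=\frac k{k+1},\qquad \beta=\frac1p\Big(1-\frac4k\Big).
\]
\end{proposition}

\begin{proof}
The vector $e^u_f(z_*)$ is contracted by $g$ in the past and in the future, so $g$ is
not Anosov. The shadowing lemma gives a continuous surjection $h$ with
$h\circ g=f\circ h$ and $d(h,\mathrm{id})\le C_1\eta$. Constants that may depend on
$\eta$ are denoted $C_\eta$. The distances $d^u,d^s$ refer to $f$.

Consider two $g$-orbits during a time interval in which they are at distance at most
$5C_1\eta$. Let $t_i$ be the \emph{visits}, that is, the times at which one of them
is in $B_\eta$. Let $x_i,y_i$ be their positions at time $t_i$, and put
\begin{gather*}
\rho_i=\max\{|x_i-z_*|,|y_i-z_*|\}\le C\eta,\qquad e_i=d(x_i,y_i)\le C\rho_i,\\
a_i=d^u(\Theta x_i,\Theta y_i),\qquad b_i=d^s(x_i,y_i).
\end{gather*}
Write $K^u_i$ and $K^s_i$ for $J^u_T(\Theta x_i)$ and $J^s_T(\Theta x_i)$, where
$T=t_{i+1}-t_i$. Then
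\begin{gather}
\rho_i^{p-1}e_i\le C(a_i+b_i),\qquad a_i\le Ce_{i+1}/K^u_i,\qquad
b_{i+1}\le Ce_i/K^s_i,\label{d1}\\
K^u_i\ge c\rho_{i+1}^{-k},\qquad K^s_i\ge c\rho_i^{-k}.\label{d2}
\end{gather}
To get the first inequality, use a $C^1$ chart that straightens both foliations of
$f$. In it, the derivative of the first component of $\Theta$ with respect to the first
variable is comparable to $\theta$, and $\theta\ge c$ just outside $B_\eta$. Now
integrate along the segment from $y_i$ to $x_i$, as in Lemma \ref{compare}. The other
inequalities come from bounded distortion and Lemma \ref{background}(2). The system
\eqref{d1}--\eqref{d2} is symmetric under time reversal. Also $K^u_i\ge c\eta^{-k}$, so
any constant is smaller than $(K^u_i)^{1/k}$ when $\eta$ is small.

Suppose that $a_i\ge b_i$. Then $e_i\le C\rho_i^{-2}a_i$, so
$b_{i+1}\le C\rho_i^{k-2}a_i\le a_i$. On the other hand
\[
a_{i+1}+b_{i+1}\ge c\rho_{i+1}^2K^u_ia_i\ge c(K^u_i)^{1-2/k}a_i .
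\]
Therefore
\begin{equation}\label{cone}
a_i\ge b_i\quad\Longrightarrow\quad a_{i+1}\ge(K^u_i)^{1-3/k}a_i\ge b_{i+1}.
\end{equation}

Let $x,y$ be points such that $\hat d=d(hx,hy)$ is much smaller than $\eta$. Let
$N\le\infty$ be maximal with $d(f^thx,f^thy)\le3C_1\eta$ for $0\le t\le N$, and put
$J_t=J^u_t(hx)$. The preceding estimates apply on $[0,N]$, and
$K^u_i\asymp J_{t_{i+1}}/J_{t_i}$. If $N<\infty$, then
\begin{equation}\label{sep}
d^u(hx,hy)\le C\eta/J_N,\qquad \hat d\ge c\eta/J_N,\qquad d(g^Nx,g^Ny)\ge c\eta .
\end{equation}

\smallskip\noindent\emph{The exponent of $h$.}
If $N=\infty$, then $d^u(hx,hy)=0$. Otherwise let $n$ be the number of visits in
$[0,N)$. Then
\[
d(g^Nx,g^Ny)\le C^{n+1}J_N\,d(x,y)\le CJ_N^{1+1/k}d(x,y).
\]
With \eqref{sep} this gives $d^u(hx,hy)\le C_\eta d(x,y)^\alpha$. Reversing time gives
the same bound for $d^s(hx,hy)$.

\smallskip\noindent\emph{The exponent of $h^{-1}$.}
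Assume first that $t_0=0$ is a visit. By symmetry we may suppose that $a_0\ge b_0$, so
that $e_0^p\le Ca_0$. Take a finite $N'$ with $1\le N'\le N$, and let $t_n$ be the last
visit in $[0,N')$. Then $a_n\le CJ_{t_n}/J_{N'}$, while \eqref{cone} gives
$a_n\ge J_{t_n}^{1-4/k}a_0$. Hence $a_0\le CJ_{N'}^{-(1-4/k)}$. Taking $N'=N$ and using
\eqref{sep}, or letting $N'\to\infty$ if $N=\infty$, we obtain
$d(x,y)\le C_\eta\hat d^{\,\beta}$. After enlarging $C_\eta$, this holds at a visit
whatever the size of $\hat d$.

In general, if $t$ is the first visit in $[0,N)$, then
\[
d^u(x,y)\le CJ_t^{-1}d(g^tx,g^ty)\le C_\eta J_t^{-1}(J_t\hat d)^\beta
\le C_\eta\hat d^{\,\beta}.
\]
If there is no such visit, then $d^u(x,y)\le C\hat d$ by \eqref{sep}, or $d^u(x,y)=0$
when $N=\infty$. The same argument in the past bounds $d^s(x,y)$. So $h$ is injective
and $h^{-1}$ is $\beta$-H\"older.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
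The product of the exponents in Proposition \ref{criterion} tends to $1/p$ as
$k\to\infty$. Let $\Theta=(U,S)$ be given by Lemma \ref{model}, and put
$\Theta^\eta(z)=\eta\Theta(z/\eta)$ in the chart at $R$.

For $r<3$, choose $p>r$ close to $r$ and take $f=f_0$, $z_*=0$. By Lemma
\ref{background}(1), the function $\theta$ of $\Theta^\eta$ satisfies, on $B_\eta$,
\[
\theta(z)=\partial_uU(z/\eta)+O(|z|^3)\ge c|z/\eta|^{p-1}-C|z|^3\ge|z|^{p-1}
\]
when $\eta$ is small, and it vanishes at $0$. So $f_0\circ\Theta^\eta$ is the required
$C^r$ example.

For the analytic example take $p=3$ and fix a small $\eta$. For small $\nu\in\R^3$ put
$\Theta_\nu=\Psi'_\nu\circ\Theta^\eta\circ\Psi_\nu$. Here $\Psi_\nu,\Psi'_\nu$ are
smooth families of diffeomorphisms supported in $B_\eta$ and equal to the identity for
$\nu=0$. On a fixed neighbourhood of the origin they are given by
\[
\Psi_\nu(u,s)=(u,s-\nu_1),\qquad \Psi'_\nu(u,s)=(u+\nu_2+\nu_3s,s).
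\]
Consider
\[
\hat\theta_{\nu,f}(z)=\det\big(D\Theta_\nu(z)\hat e^u_f(z),\
\hat e^s_f(\Theta_\nu z)\big),
\]
which depends continuously on $(\nu,f)$ in the $C^2$ topology. For $(\nu,f)=(0,f_0)$
it equals $\partial_uU(z/\eta)$, which has a nondegenerate minimum at $0$. So for
$(\nu,f)$ close to $(0,f_0)$ it has a unique critical point $z_*=z_*(\nu,f)$ near $0$.
This point depends continuously on $(\nu,f)$, and
\begin{equation}\label{morse}
\hat\theta_{\nu,f}(z)-\hat\theta_{\nu,f}(z_*)\ge c|z-z_*|^2/\eta^2
\qquad(z\in B_\eta).
\end{equation}
Define $\Xi(\nu,f)\in\R^3$ as follows. Its first coordinate is the signed distance from
$z_*$ to $V^u_f$ in the $s$-direction. Its second is the signed distance from
$\Theta_\nu z_*$ to $V^s_f$ in the $u$-direction. Its third is
$\hat\theta_{\nu,f}(z_*)$. Near the origin,
\[
\hat\theta_{\nu,f_0}(z)=(\partial_uU+\nu_3\partial_uS)\big((u,s-\nu_1)/\eta\big).
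\]
This function is even about $(0,\nu_1)$, because $\Theta$ is odd. Hence
$z_*(\nu,f_0)=(0,\nu_1)$ and $\Xi(\nu,f_0)=\nu$.

Write a lift of $f_0\circ\Theta_\nu$ as $L$ plus a periodic map, and replace the
periodic map by its Fourier sum of order $j$. For large $j$ we get real analytic
diffeomorphisms $g_{\nu,j}$, continuous in $\nu$. The maps
$f_{\nu,j}=g_{\nu,j}\circ\Theta_\nu^{-1}$ converge to $f_0$ in $C^5$ as $j\to\infty$,
uniformly for $\nu$ in a small closed ball. So $\nu\mapsto\Xi(\nu,f_{\nu,j})$ is
uniformly close to the identity of this ball, and by Brouwer's theorem it has a zero
$\nu$.

Put $f=f_{\nu,j}$. Then $z_*\in V^u_f$, $\Theta_\nu z_*\in V^s_f$ and
$\hat\theta_{\nu,f}(z_*)=0$. By Lemma \ref{background}(1), the function $\theta$ of
$(f,\Theta_\nu)$ differs from $\hat\theta_{\nu,f}$ by $O(|z-z_*|^3)$. By \eqref{morse},
Proposition \ref{criterion} applies to the analytic map
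$g_{\nu,j}=f\circ\Theta_\nu$.
\end{proof}

\section{On Katok's question above the critical exponent}\label{s5}

In this section $g,\alpha,\beta,r$ are as in Theorem \ref{thC}, and
$h\circ g=f\circ h$ with $f$ a $C^1$ Anosov diffeomorphism. The surface is then
$\T^2$, and we compute in flat coordinates on its universal cover.

Fisher's argument turns a bounded orbit of a tangent vector into a pseudo-orbit, with
quadratic errors. We use instead two true orbits, placed symmetrically about the given
one, so that the quadratic terms cancel in their difference. To follow them for long
enough we need an upper bound for $Dg^n$. Choose a metric adapted to $f$, and put
\[
\chi(x)=\log\|Df|E^u(hx)\|\ge c,\qquad \chi_n=\sum_{j=0}^{n-1}\chi\circ g^j .
\]

\begin{lemma}\label{growth}
For every $\eps>0$ there is $C$ such that
$\|Dg^n(x)\|\le C\exp(\chi_n(x)/\alpha+\eps n)$ for all $x$ and all $n\ge0$.
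\end{lemma}

\begin{proof}
For a subadditive sequence $(\varphi_n)$ of continuous functions,
$\lim\frac1n\max\varphi_n$ is the supremum of $\lim\frac1n\int\varphi_n\,d\mu$ over the
ergodic measures $\mu$; see \cite{Sc,SS}. We apply this to
$\varphi_n=\log\|Dg^n\|-\chi_n/\alpha$. It suffices to show that the top Lyapunov
exponent $\la_\mu$ of an ergodic measure $\mu$ of $g$ satisfies
$\alpha\la_\mu\le\int\chi\,d\mu$.

We may assume $\la_\mu>0$. Let $0<\la'<\la_\mu$. By the unstable manifold theorem
\cite{Ru}, for $\mu$-almost every $x$ there is $y\ne x$ with
$d(g^{-n}x,g^{-n}y)\le Ce^{-\la'n}$ for all $n\ge0$. Then
$d(f^{-n}hx,f^{-n}hy)\le Ce^{-\alpha\la'n}$, so $hx$ and $hy$ are distinct points of
one unstable curve of $f$. By the continuity of $\chi$ and Birkhoff's theorem, for
almost every $x$ the arc between them shrinks under $f^{-n}$ at exactly the exponential
rate $\int\chi\,d\mu$. Hence $\alpha\la'\le\int\chi\,d\mu$.
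\end{proof}

\begin{proposition}\label{bounded}
If some nonzero tangent vector has a bounded orbit under $Dg$, then
$\alpha\beta\le1/r$.
\end{proposition}

\begin{proof}
Let $v\neq0$ be a vector at $x$ such that $v_n=Dg^n(x)v$ satisfies $|v_n|\le1$ for all
$n\in\Z$. Fix $0<\eps<(r-1)/3$. Put $A_n=Dg(g^nx)$ and
$\Lambda_n=\exp(\chi_n(x)/\alpha+\eps n)$. By Lemma \ref{growth},
\begin{equation}\label{prop}
\|A_{n-1}\cdots A_j\|\le C\Lambda_n/\Lambda_j\qquad(0\le j\le n).
\end{equation}
For small $t>0$ let $N$ be the largest integer with $\Lambda_N\le t^{1-r+3\eps}$. Then
$\Lambda_N\ge c\,t^{1-r+3\eps}$ and $N\le C_0\log(1/t)$, with $C_0$ independent of
$\eps$. Put
\[
y_n^\pm=g^n(x\pm tv/2),\qquad \xi_n=y_n^+-y_n^-,\qquad
\zeta_n=\tfrac12(y_n^++y_n^-)-g^nx ,
\]
and let $\sigma=\min\{r,2\}$. Thus $\xi_0=tv$ and $\zeta_0=0$. Expand $g$ at the
midpoint of $y_n^+$ and $y_n^-$. The terms of even order cancel in the difference, and
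we get
\begin{align}
\zeta_{n+1}&=A_n\zeta_n+O(|\zeta_n|^\sigma+|\xi_n|^\sigma),\label{even}\\
\xi_{n+1}&=A_n\xi_n+O(|\zeta_n|^{\sigma-1}|\xi_n|+|\xi_n|^r).\label{odd}
\end{align}
We claim that, if $t$ is small,
\begin{equation}\label{boot}
|\zeta_n|\le t^{\sigma-\eps}\Lambda_n\le t^{2\eps},\qquad |\xi_n|\le2t
\qquad(0\le n\le N).
\end{equation}
The middle inequality holds because $\sigma\ge r-1$. Assume \eqref{boot} for the times
$j<n$. The error in \eqref{even} at time $j$ is at most
$C(t^{2\eps(\sigma-1)}+t^\eps)\,t^{\sigma-\eps}\Lambda_j$. By \eqref{prop},
\[
|\zeta_n|\le CN(t^{2\eps(\sigma-1)}+t^\eps)\,t^{\sigma-\eps}\Lambda_n
\le t^{\sigma-\eps}\Lambda_n .
\]
Since $\sigma(\sigma-1)\ge r-1$ and $\Lambda_j\ge1$, we have
$|\zeta_j|^{\sigma-1}\le t^{r-1-\eps}\Lambda_j$. So the error in \eqref{odd} is at most
$Ct^{r-\eps}\Lambda_j$, and
\[
|\xi_n-tv_n|\le CNt^{r-\eps}\Lambda_n\le CNt^{1+2\eps}\le t .
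\]
This proves \eqref{boot}.

Let $q^\pm=h(y_0^\pm)$. For $0\le n\le N$, the points $f^nq^\pm$ are at distance at
most $Ct^\alpha$ from each other, and their distance to $f^nhx$ tends to zero with $t$,
uniformly in $n$. Pull back the unstable arc that defines $d^u(f^Nq^+,f^Nq^-)$. By the
uniform continuity of $Df|E^u$,
\[
d^u(q^+,q^-)\le Ct^\alpha e^{\eps N-\chi_N(x)}
\le Ct^\alpha e^{2\eps N}\Lambda_N^{-\alpha}\le Ct^{r\alpha-(2C_0+3)\eps}.
\]
The same argument for $g^{-1}$ gives a bound of the same form for $d^s(q^+,q^-)$.
Therefore
\[
t|v|\le Cd(q^+,q^-)^\beta\le Ct^{r\alpha\beta-C'\eps},
\]
with $C'$ independent of $\eps$. Let $t\to0$, and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Ma\~n\'e \cite{Ma} proved the following for diffeomorphisms of closed manifolds. If no
nonzero tangent vector has a bounded orbit, and the stable manifolds of all periodic
points have the same dimension, then the diffeomorphism is Anosov. The first condition
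holds by Proposition \ref{bounded}. It makes the periodic points hyperbolic, and the
conjugacy with $f$ shows that they are all saddles.
\end{proof}

Three questions are left open. We do not decide the equality case
$\alpha\beta=1/\min\{r,3\}$. The proof of Theorem \ref{thC} uses that $f$ has a single
rate of expansion and a single rate of contraction along each orbit, and we do not know
whether $\alpha\beta>1/3$ suffices for smooth diffeomorphisms in higher dimensions.
Finally, we do not know a counterexample on $\T^2$ that is analytic and area preserving
at the same time.

\begin{thebibliography}{99}

\bibitem{BC} M. Benedicks and L. Carleson, \emph{On iterations of $1-ax^2$ on
$(-1,1)$}, Ann. of Math. 122 (1985).

\bibitem{BDV} C. Bonatti, L. J. D\'\i az and F. Vuillemin, \emph{Cubic tangencies and
hyperbolic diffeomorphisms}, Bol. Soc. Brasil. Mat. 29 (1998).

\bibitem{CLR} Y. Cao, S. Luzzatto and I. Rios, \emph{Some non-hyperbolic systems with
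strictly non-zero Lyapunov exponents for all invariant measures: horseshoes with
internal tangencies}, Discrete Contin. Dyn. Syst. 15 (2006); arXiv:math/0306041.

\bibitem{Ca} M. Carvalho, \emph{First homoclinic tangencies in the boundary of Anosov
diffeomorphisms}, Discrete Contin. Dyn. Syst. 4 (1998).

\bibitem{COP} A. Castro, K. Oliveira and V. Pinheiro, \emph{Shadowing by non uniformly
hyperbolic periodic points and uniform hyperbolicity}, Nonlinearity 20 (2007).

\bibitem{DG} J. DeWitt and A. Gogolev, \emph{Dominated splitting from constant periodic
data and global rigidity of Anosov automorphisms}, arXiv:2309.07323.

\bibitem{En} H. Enrich, \emph{A heteroclinic bifurcation of Anosov diffeomorphisms},
Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{Fi} T. Fisher, Ph.D. thesis, Pennsylvania State University, 2006.

\bibitem{Go} A. Gogolev, \emph{Diffeomorphisms H\"older conjugate to Anosov
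diffeomorphisms}, Ergodic Theory Dynam. Systems 30 (2010); arXiv:0809.0529.

\bibitem{Ja} M. Jakobson, \emph{Absolutely continuous invariant measures for
one-parameter families of one-dimensional maps}, Comm. Math. Phys. 81 (1981).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of
dynamical systems}, Cambridge University Press, 1995.

\bibitem{Ma} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds},
Trans. Amer. Math. Soc. 229 (1977).

\bibitem{Ru} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ.
Math. IH\'ES 50 (1979).

\bibitem{Sc} S. J. Schreiber, \emph{On growth rates of subadditive functions for
semiflows}, J. Differential Equations 148 (1998).

\bibitem{SS} R. Sturman and J. Stark, \emph{Semi-uniform ergodic theorems and
applications to forced systems}, Nonlinearity 13 (2000).

\bibitem{Ti} S. Tikhomirov, \emph{H\"older shadowing on finite intervals}, Ergodic Theory
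Dynam. Systems 35 (2015); arXiv:1106.4053.

\end{thebibliography}

\end{document}
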